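\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbV}{{\mathbb V}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newenvironment{pf}[1][Proof]{\noindent\textbf{#1:}}{\hfill$\Box$\medskip}

\begin{document}

\title{Microscopic Foundations of Passive Microrheology}
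\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Passive microrheology infers the viscoelastic moduli of a complex fluid from the thermal motion of an embedded bead. The inference rests on two postulates of Mason \& Weitz (Physical Review Letters; 1995): the bead obeys a Gaussian generalized Langevin equation, and its memory kernel is proportional to the relaxation modulus of the bulk material. This paper proves both, in the limit of a large bead, for a three-dimensional suspension of interacting soft Brownian particles in a fluctuating Stokes solvent. All particles move, and their hydrodynamic interactions are neither truncated nor preaveraged. The result holds at every density and temperature at which the Gibbs state is unique, with no small parameter and no assumed rate of mixing or relaxation. The limit does not depend on the surface potential of the bead. We also construct the bulk modulus and derive the formula of two-point microrheology for tracers of microscopic size.
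\end{abstract}

\section{Introduction}

A rheometer deforms a sample and records its resistance. Passive microrheology aims at the same information by watching a small bead wander through the sample. The link between the two experiments is the generalized Stokes--Einstein relation (GSER) of Mason \& Weitz (MW) \cite{MW}. For a bead of radius $R$ and displacement $X(t)$, it reads
\begin{equation}\label{e:gser}
\int_0^\infty e^{-st}\,\E|X(t)|^2\,dt\approx\frac{k_BT}{\pi R\,s^2\,\eta(s)},
\end{equation}
where $\eta(s)$ is the complex viscosity of the bulk material. The relation is routinely used to convert a mean squared displacement (MSD) into storage and loss moduli \cite{SM}.

In their survey of the subject, Didier, McKinley, Hill and Fricks \cite{DMHF} point out what is being assumed. First, the bead is taken to follow a generalized Langevin equation (GLE) with Gaussian noise. Second, the memory kernel of that equation is identified with a bulk property of the medium. They ask whether the GLE is the right kind of model, they warn that surface chemistry affects what a bead reports, and they note the lack of a model of the bead--medium interaction on the level of the stochastic immersed boundary method \cite{AKP}. Our goal is to start from a model of that kind and to turn both assumptions into theorems.

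Earlier work approaches the problem from three sides. The GLE can be derived from a bath of harmonic oscillators \cite{FKM}, and it is well understood once the kernel is prescribed \cite{MN,HM}. In physics, \eqref{e:gser} is justified by treating the medium as a viscoelastic continuum from the outset \cite{LL,SM}. Formal microscopic expressions for the diffusivity of a probe are also available, and the large-probe limit serves there as a requirement that a theory ought to meet \cite{EHM}. In mathematics, the effective viscosity of a non-dilute suspension has been constructed for a frozen configuration \cite{DG}. A viscoelastic stress has been derived for Brownian particles with fixed centers at vanishing volume fraction \cite{HLM}, and Doi-type models for moving non-Brownian particles in a dilute regime \cite{Du}. The last of these papers describes the coupling of homogenization with the dynamics of the microstructure as an open problem. We carry out this coupling at equilibrium and in linear response. To our knowledge, the outcome is the first proof of \eqref{e:gser} for a medium made of interacting particles.

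In Section \ref{physics}, we describe the model and state that it has a bulk complex viscosity (Theorem \ref{t:bulk}). In Section \ref{inference}, we state the main result, which says that a large bead follows the GLE with exactly this viscosity (Theorem \ref{t:probe}). We then turn to two-point microrheology (Theorem \ref{t:two}), outline the argument, and list what remains open. The proofs are in the Appendix.

\section{Physical Models}\label{physics}

\subsection{The medium and the probe}

We choose units in which $k_BT$, the solvent viscosity and the slip friction of a suspended particle all equal one. There are finitely many species of particles, each with a fixed positive activity. Species labels are left out of the notation.

For a configuration $\omega=\{x_i\}$, write $\tau_xg(\omega)=g(\omega-x)$. A measurable function $g$ is \emph{local} if it depends only on the particles in a fixed bounded set and is bounded by a polynomial in their number. It is \emph{smooth local} if it is also $C^\infty$ in the positions and each derivative has such a bound. For $I\subset\omega$, put
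\[
g^I(\omega)=g(\omega\setminus I),\qquad \Delta_Ig=\sum_{I'\subset I}(-1)^{|I'|}g^{I'}.
\]
Fix a range $r>0$, and let $B_r$ be the open ball of radius $r$ about the origin. We make three assumptions on the energy $H$ of a finite configuration, in $\bbR^3$ or on a large torus.
\begin{itemize}
\item[($H_1$)] $H=\int\tau_xh\,dx$, where $h$ is smooth local, is rotation invariant, depends only on the particles in $B_{r/2}$, and satisfies $h(\emptyset)=0$.
\item[($H_2$)] If $|I|\in\{1,2\}$ and $n_I$ is the number of particles within distance $r$ of $I$, then
\[
H-H^I\ge-C,\qquad \sum_k|\nabla_k\Delta_IH|\le C\sqrt{n_I}\,e^{(H-H^I)/2}.
\]
\item[($H_3$)] $|\nabla^2H(v,v)|\le C\sum_{|x_i-x_j|<r}|v_i-v_j|^2$ for all $v=(v_i)$.
\end{itemize}
The basic example is
\begin{equation}\label{e:example}
H=\sum_{i<j}\Phi(x_i-x_j)+\sum_iF\Big(\sum_jb(x_i-x_j)\Big).
\end{equation}
Here $\Phi,b\ge0$ are smooth, radial and compactly supported, $b(0)>0$, and $F$ is smooth and constant for large arguments. Both $\Phi$ and $F$ may depend on the species. The first term is a soft repulsion, and the second allows attractions that saturate, as in reversible aggregation. Neither has to be weak. The assumptions are checked in Section \ref{s:example}.

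The sample fills a cubic torus of side $L$. The probe is a ball of radius $R$. Positions are measured from its center, so it occupies $B_R$. All limits are taken as
\[
R\to\infty,\qquad L/R\to\infty,
\]
with the medium held fixed. The surface chemistry is described by a smooth radial potential $W$, which may depend on the species and on $R$. We assume that $W=0$ outside $B_{R+r}$, that $W\ge-C$ and $|W'|+|W''|\le C$, and that $\nabla W$ is supported in a set $\Sigma\subset\{R/2\le|x|\le R+r\}$ with $\int_\Sigma e^{-W}\le CR^2$. This allows an adsorbing or a depleting layer, backed by a ramp that expels particles from the interior of the probe.

Let $\cH=H+\sum_iW(x_i)$, and let $\E$ denote expectation under the grand canonical Gibbs measure with energy $\cH$. We also consider the sample \emph{without a probe}. In that case $W=0$, and $R$ is just a macroscopic length.

The last assumption is that the medium is in a single isotropic phase. Below, $K$ is any compact subset of $\bbR^3$, disjoint from the closed unit ball if the probe is present.
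\begin{itemize}
\item[($P$)] There is a Gibbs measure $\mu$ for $H$ on $\bbR^3$, invariant under rotations and ergodic under translations, such that $\E\,\tau_xg\to\mu(g)$ uniformly in $x\in RK$, for every local $g$ and every $K$, both with and without the probe.
\end{itemize}
This holds whenever the Gibbs measure is unique (Section \ref{s:example}). No rate of convergence is required.

\subsection{Motion in a fluctuating solvent}

Let $\bbV$ be the space of divergence-free $H^1$ flows $u$ on the torus that have mean zero and are rigid on the probe, that is, $u(x)=U+\Omega\times x$ on $B_R$. Without a probe we drop this constraint and set $U=\Omega=0$. A \emph{motion} of a system of $N$ particles is a pair $y=(u,w)\in\bbV\oplus\bbR^{3N}$, where $w_i$ is the slip of particle $i$ through the solvent. Its squared norm is the rate of dissipation,
\[
\|y\|^2=\int|\nabla u|^2dx+\sum_i|w_i|^2 .
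\]
We identify $u$ with $(u,0)$. As in the immersed boundary method, a particle feels the averaged flow $\bar u=\phi*u$, where $\phi$ is a smooth radial probability density supported in $B_r$. The velocities relative to the probe are therefore $v=Py$, where
\[
v_i=P_iy=\bar u(x_i)-U+w_i .
\]

A \emph{field} $Y$ is a motion that depends smoothly on the positions. For a function $f$ and a field $Y$, define
\[
Df=P^*\nabla f,\qquad D_Yf=\ip{Y}{Df},\qquad \delta Y=\nabla\cH\cdot PY-\dv(PY).
\]
Integration by parts gives $\E\,D_Yf=\E[f\,\delta Y]$. The flow component of $-D\cH$ solves the Stokes equations driven by the forces on the particles and on the probe, with no-slip conditions on the freely rotating probe. Adding the thermal noise dictated by the fluctuation-dissipation theorem yields
\begin{equation}\label{e:sde}
dx_i=P_i\big(-D\cH\,dt+\sqrt2\circ d\mathbf B\big),\qquad dX=U\big(-D\cH\,dt+\sqrt2\,d\mathbf B\big),\qquad X(0)=0.
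\end{equation}
Here $\mathbf B$ is a cylindrical Brownian motion on $\bbV\oplus\bbR^{3N}$, and $U(\cdot)$ extracts the velocity of the probe from a motion. This is Brownian dynamics with hydrodynamic interactions in the sense of Ermak and McCammon \cite{EM}, with mobility matrix $PP^*$. The configuration is a reversible elliptic diffusion with generator $-\delta D$. We start it in equilibrium.

\subsection{The complex viscosity}

No memory kernel appears in \eqref{e:sde}, so the bulk viscosity has to be defined by a mechanical experiment. We represent an external force by the flow $a\in\bbV$ that it would produce in the pure solvent. Two kinds of \emph{forcing} are needed.
\begin{itemize}
\item[($F_1$)] With the probe, a force in direction $\theta\in\bbR^3$: \ $\ip{a}{u}=\sqrt R\,\theta\cdot U$.
\item[($F_2$)] Without the probe, a body force with profile $\psi\in C_c^\infty(\bbR^3;\bbR^3)$: \ $\ip{a}{u}=R^{-5/2}\int\psi(x/R)\cdot u\,dx$.
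\end{itemize}
For two forcings of the same kind, $\ip{a}{a'}$ converges to a limit $\kappa(a,a')$. It is given, respectively, by Stokes' law and by the Oseen tensor:
\[
\kappa=\frac{\theta\cdot\theta'}{6\pi},\qquad \kappa=\iint\psi(x)\cdot\mathcal O(x-x')\psi'(x')\,dx\,dx',\qquad \mathcal O(x)=\frac{1}{8\pi|x|}\Big(\mathrm{Id}+\frac{x\otimes x}{|x|^2}\Big).
\]

Suppose that $\epsilon e^{st}a$ is added to $-D\cH$ in \eqref{e:sde}. Imaginary $s$ corresponds to an oscillatory test. To first order in $\epsilon$, the forced solution of the Fokker--Planck equation has density $1-\epsilon e^{st}f$ relative to equilibrium, where
\begin{equation}\label{e:resolvent}
sf+\delta V_s=0,\qquad V_s=a+Df .
\end{equation}
Since $\E[f\,\delta a']=\E\ip{a'}{Df}$, the mean flow, tested against $a'$, is $\epsilon e^{st}\,\E\ip{a'}{V_s}$.

\begin{theorem}\label{t:bulk}
Assume $(H_1)$--$(H_3)$ and $(P)$. There is a bounded completely monotone function $G$, depending only on $H$, $\mu$ and $\phi$, with the following property. Let
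\[
\eta(s)=1+\int_0^\infty e^{-st}G(t)\,dt,
\]
continued analytically to $\mathbb C\setminus(-\infty,0]$. Then, for all such $s$ and all forcings $a,a'$ of kind $(F_2)$,
\[
\E\ip{a'}{V_s}\to\frac{\kappa(a,a')}{\eta(s)} .
\]
Moreover, $G$ vanishes identically only if $H$ does not depend on the positions.
\end{theorem}

In other words, the mean flow under any macroscopic force solves the Stokes equations with viscosity $\eta(s)$. Thus $G$ is the relaxation modulus of the material, and $s\eta(s)$ on the imaginary axis is its complex shear modulus. Every interacting medium in our class is viscoelastic.

\section{Inference from Particle Paths}\label{inference}

\subsection{The Generalized Langevin Equation and the GSER}

\begin{theorem}\label{t:probe}
Assume $(H_1)$--$(H_3)$ and $(P)$. Then $\sqrt R\,X$ converges in law in $C([0,\infty);\bbR^3)$, together with its covariances, to a centered Gaussian process with stationary increments. The coordinates of the limit are independent, and their common variance $m(t)$ is determined by
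\begin{equation}\label{e:mw}
\int_0^\infty e^{-st}m(t)\,dt=\frac{1}{3\pi s^2\eta(s)},\qquad s>0,
\end{equation}
where $\eta$ is the bulk viscosity of Theorem \ref{t:bulk}. Each coordinate $X_\infty$ solves, in the sense of distributions, the massless GLE
\begin{equation}\label{e:gle}
6\pi\Big(\dot X_\infty(t)+\int_0^tG(t-t')\dot X_\infty(t')\,dt'\Big)=F_{\rm th}(t),
\end{equation}
where $F_{\rm th}$ is a stationary Gaussian noise with covariance $6\pi\big(2\delta_0(t)+G(|t|)\big)$.
\end{theorem}

Summing \eqref{e:mw} over the three coordinates and restoring units gives \eqref{e:gser}, with the constant of MW. Several consequences for data analysis follow.

First, the limit does not involve $W$. A surface layer of microscopic thickness causes no bias to leading order in $R$. Second, the whole path is asymptotically Gaussian, which is the premise of likelihood methods for the GLE. Third, the proof shows that $m$ is increasing and concave, so the limit is never superdiffusive. It is subdiffusive exactly when $G$ is not integrable. By Karamata's theorem, for $0\le\alpha\le1$, $m(t)$ is asymptotic to a positive multiple of $t^\alpha$ as $t\to\infty$ if and only if $s\eta(s)$ is asymptotic to a positive multiple of $s^\alpha$ as $s\downarrow0$. This is the identity of exponents on which the spectral inference in \cite{DMHF} is based.

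\subsection{Two-point microrheology}

Theorem \ref{t:probe} says nothing about a tracer as small as the microstructure. For such tracers, Crocker et al \cite{Cr} proposed to use the cross-correlation of distant pairs. In the sample without a probe, call one species the tracers, and let $c_1$ be its density under $\mu$. Its interactions with the other species are restricted only by our assumptions. Define
\[
\Psi_R(t)=\frac{1}{c_1R^{5/2}}\sum_{\text{tracers }i}\int_0^t\psi\big(x_i(t')/R\big)\circ dx_i(t').
\]
The variance of $\Psi_R(t)$ is a weighted sum of the cross-correlations of tracer displacements at separations of order $R$.

\begin{theorem}\label{t:two}
Assume $(H_1)$--$(H_3)$ and $(P)$. The finite-dimensional distributions of $\Psi_R$ converge to those of a centered Gaussian process with stationary increments, and
\[
\E\,\Psi_R(t)^2\to6\pi\,m(t)\iint\psi(x)\cdot\mathcal O(x-x')\psi(x')\,dx\,dx' .
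\]
The terms that correlate a tracer with itself contribute $O(R^{-2})$.
\end{theorem}

In this averaged sense, the cross-correlation at separation $x$ is $6\pi m(t)\mathcal O(x)$. Its component along $x$ has Laplace transform $1/(2\pi|x|s^2\eta(s))$, which is the formula used in \cite{Cr,LL}.

\subsection{Outline of the argument}

For real $s>0$, equation \eqref{e:resolvent} says that
\begin{equation}\label{e:J}
J(V_s,Z)=\E\ip{a}{Z}\ \text{ for all fields }Z,\qquad J(Y,Z)=\E\,j(Y,Z),\qquad j(Y,Z)=\ip YZ+s^{-1}\delta Y\,\delta Z .
\end{equation}
We homogenize this problem for fields. Passing from functions to fields in this way follows Helffer and Sj\"ostrand \cite{HS} and Naddaf and Spencer \cite{NS}. The candidate solution is a Stokes flow plus a sum of local correctors, in the spirit of \cite{Va,GGM}. By construction it nearly satisfies \eqref{e:J} against fields supported in a cube. The difficulty is to cut the true solution into such fields, because $\delta V_s$ does not by itself control $\delta$ of the pieces.

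The main new ingredient is a regularity estimate that permits this cutting (Proposition \ref{p:reg}). The usual Bochner argument does not close, since the local number of particles is unbounded. We close it by estimating how $V_s$ changes when one or two particles are deleted. This works at any density, provided that $s$ is large. Large $s$ is enough, because reversibility makes the response a Stieltjes transform. The approximation also shows that $\|V_s\|^2$ is asymptotically deterministic, and Gaussianity then follows from a martingale decomposition in the spirit of \cite{KV}.

\subsection{Remaining Challenges}

The suspended particles are soft, and they are coupled to the solvent through the kernel $\phi$. Hard cores, lubrication forces and permanent bonds are not covered. The theorems give no rate in $R$, and they concern fixed times. In particular, we do not interchange the limits $R\to\infty$ and $t\to\infty$. Finally, we do not determine the decay of $G$. Whether some energy in our class produces a non-integrable $G$, and hence asymptotic subdiffusion, is left open.

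\section{Appendix}

We write $\lesssim$ for inequalities with constants independent of $R$ and $L$, and $J(Y)$ for $J(Y,Y)$, and likewise for other forms. We use the Georgii--Nguyen--Zessin identity \cite{De}: for nonnegative $F$,
\begin{equation}\label{e:gnz}
\E\sum_{I\subset\omega,\,|I|=k}F(I,\omega\setminus I)=\frac1{k!}\,\E\int F(I,\omega)\,e^{-(\cH(\omega\cup I)-\cH(\omega))}\,dI .
\end{equation}
Here $dI$ integrates over $k$ positions and sums over species with their activities. By ($H_2$), the exponential is at most $C^k$. In particular, the translates of a local function have uniformly bounded moments of all orders.

The Sobolev inequality $\|u\|_{L^6}\lesssim\|u\|$ holds on $\bbV$ uniformly in $L$. It gives
\begin{equation}\label{e:sob}
|\bar u(x)|+R^{1/2}|U|+R^{3/2}|\Omega|+R^{-1}\|u\|_{L^2(RK)}+R^{-1}\|\bar u-U\|_{L^2(RK)}\lesssim\|u\| .
\end{equation}
Hence $\|P_i\|\lesssim1$.

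\subsection{Regularity of the response}

For a field $Y$, let $Y^I(\omega)$ be $Y(\omega\setminus I)$, extended by $w_i=0$ on $I$, and define $\Delta_IY$ as for functions. Let $\cD Y=(\nabla Y)P$ be the finite-rank operator that sends a motion $y$ to the derivative of $Y$ along $Py$. Put
\[
d_k(Y)=\E\sum_{|I|=k}\|\Delta_IY\|^2,\qquad \tn{Y}^2=d_0(Y)+d_1(Y)+d_2(Y)+\E\|\cD Y\|_{HS}^2 .
\]

\begin{proposition}\label{p:reg}
(i) Every field satisfies $\E(\delta Y)^2\lesssim\tn Y^2$.

(ii) There is $s_0$, independent of $R$ and $L$, such that $\tn{V_s}\le C_s\|a\|$ for all $s\ge s_0$ and $a\in\bbV$.
\end{proposition}

\begin{pf}
\emph{Step 1: weights.} Let $n(x)$ be one plus the number of particles within distance $5r$ of $x$, and let $N_\Sigma$ be the number of particles in $\Sigma$. For $Y=(u,w)$, set
\[
\cN_1(Y)=\int n|\nabla u|^2+\sum_in(x_i)|w_i|^2,\qquad \cN_2(Y)=\cN_1(Y)+\int n^2|\nabla u|^2+R|\Omega|^2N_\Sigma .
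\]
We claim that
\begin{equation}\label{e:weights}
\E\,\cN_1(Y)\lesssim d_0+d_1,\qquad \E\sum_j\cN_1(\Delta_jY)\lesssim d_1+d_2,\qquad \E\,\cN_2(Y)\lesssim d_0+d_1+d_2 .
\end{equation}
For the first bound, write the weight as a sum over nearby particles $i$, and use $Y=Y^i+\Delta_iY$. The terms with $\Delta_iY$ sum to at most $Cd_1$. In the terms with $Y^i$, \eqref{e:gnz} integrates $x_i$ over a ball of fixed radius, which gives $Cd_0$. The second bound follows in the same way from $\Delta_jY=(\Delta_jY)^i+\Delta_{ij}Y$ for $i\ne j$. For the weight $n^2$, sum over nearby pairs and use
\[
Y=Y^{ij}+(\Delta_iY)^j+(\Delta_jY)^i+\Delta_{ij}Y .
\]
For the weight $N_\Sigma$, argue as in the first bound, using $\int_\Sigma e^{-W}\lesssim R^2$ and $R^3|\Omega|^2\lesssim\|u\|^2$.

Next, let
\[
\mathrm{osc}(x)^2=\int_{x+B_{3r}}|\nabla u|^2+\sum_{|x_i-x|<3r}|w_i|^2 .
\]
The values of $\bar u$ within distance $2r$ of $x$ differ by at most $C\,\mathrm{osc}(x)$. On $B_{R-r}$ we have $\bar u-U=\Omega\times x$. Comparing $x\in\Sigma$ with the nearest point of $\overline{B_{R-r}}$, we get
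\begin{equation}\label{e:wall}
\Big|\frac x{|x|}\cdot(\bar u(x)-U)\Big|\lesssim \mathrm{osc}(x),\qquad |\bar u(x)-U|\lesssim\mathrm{osc}(x)+R|\Omega| .
\end{equation}

\emph{Step 2: proof of (i).} Let $v=PY$. Two integrations by parts give, for each fixed number of particles,
\begin{equation}\label{e:bochner}
\E(\delta Y)^2=\E\big[\nabla^2\cH(v,v)+\tr\big((\nabla v)^2\big)\big].
\end{equation}
The Hessian of $W$ is $O(1)$ in the radial direction and $O(1/R)$ in the tangential directions. So ($H_3$) and \eqref{e:wall} give $|\nabla^2\cH(v,v)|\lesssim\cN_2(Y)$. Moreover, $\nabla v$ is the sum of $P\nabla Y$ and the block diagonal matrix with blocks $\nabla\bar u(x_i)$. Therefore
\[
\tr\big((\nabla v)^2\big)=\tr\big((\cD Y)^2\big)+2\sum_i\tr\big(\nabla\bar u(x_i)P_i\nabla_iY\big)+\sum_i\tr\big(\nabla\bar u(x_i)^2\big).
\]
We have $\|P_i\|\lesssim1$ and $\sum_i|\nabla\bar u(x_i)|^2\lesssim\cN_1(Y)$. Also, $\sum_i\|\nabla_iY\|^2\le\|\cD Y\|_{HS}^2$, since $P$ is the identity on slips. It follows that
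\begin{equation}\label{e:bochner2}
\Big|\nabla^2\cH(v,v)+\tr\big((\nabla v)^2\big)-\tr\big((\cD Y)^2\big)\Big|\le\tfrac12\|\cD Y\|_{HS}^2+C\cN_2(Y).
\end{equation}
Together with \eqref{e:weights}, this proves (i).

\emph{Step 3: deleting particles.} Write $V=V_s$. Given the numbers of particles, \eqref{e:resolvent} is an elliptic equation on a compact manifold, so $f$ is smooth. The conditional mean of $\|V\|^2+sf^2$ is at most $\|a\|^2$, by \eqref{e:J}. By \eqref{e:gnz}, the quantities $d_k=d_k(V)$ and $e_k=\E\sum_{|I|=k}(\Delta_If)^2$ are therefore finite for each $L$.

We have $V^I=a+D(f^I)$, so $\Delta_IV=D\Delta_If$ for $I\neq\emptyset$. Under $V^I$, the particles of $I$ are carried by a divergence-free flow that does not depend on their positions. Thus \eqref{e:resolvent} for the configuration $\omega\setminus I$ becomes
\[
sf^I+\delta(V^I)=D_{V^I}(\cH-\cH^I).
\]
Taking alternating sums, and using $\cH-\cH^{ij}=\Delta_i\cH+\Delta_j\cH-\Delta_{ij}H$, we obtain
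\begin{align}
s\Delta_if+\delta\Delta_iV&=-D_{V^i}\Delta_i\cH,\label{e:diff1}\\
s\Delta_{ij}f+\delta\Delta_{ij}V&=-D_{(\Delta_jV)^i}\Delta_i\cH-D_{(\Delta_iV)^j}\Delta_j\cH-D_{V^{ij}}\Delta_{ij}H .\label{e:diff2}
\end{align}

Let $y$ be a motion of $\omega$. Insert a set $I$ of one or two particles with zero slip, one of them at $x$. The function $\Delta_IH$ is translation invariant, depends only on the particles within distance $2r$ of $x$, and vanishes if $I$ has diameter at least $r$. By ($H_2$) and \eqref{e:wall},
\[
|D_y\Delta_I\cH(\omega\cup I)|^2\,e^{-(\cH(\omega\cup I)-\cH(\omega))}\lesssim n_I\,\mathrm{osc}(x)^2\,1_{\{\mathrm{diam}\,I<r\}} .
\]
The integral of the right side over $I$ is at most $C\cN_1(y)$. By \eqref{e:gnz} and \eqref{e:weights}, the squares of the right sides of \eqref{e:diff1} and \eqref{e:diff2}, summed over the indices, have expectation at most
\[
C\,\E\,\cN_1(V)+C\,\E\sum_j\cN_1(\Delta_jV)\lesssim d_0+d_1+d_2 .
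\]
Multiply \eqref{e:diff1} by $\Delta_if$ and \eqref{e:diff2} by $\Delta_{ij}f$, sum, and integrate by parts. With $C_1$ independent of $s$, this gives
\begin{align*}
s(e_1+e_2)+d_1+d_2&\le C_1(e_1+e_2)^{1/2}(d_0+d_1+d_2)^{1/2}\\
&\le s(e_1+e_2)+\frac{C_1^2}{4s}(d_0+d_1+d_2).
\end{align*}
For $s\ge s_0:=C_1^2/2$, we conclude that $d_1+d_2\le d_0\le\|a\|^2$.

\emph{Step 4: the derivative.} The slip component of $V$ is $w=\nabla f$. Differentiating $V=a+P^*\nabla f$ gives $\cD V=P^*(\nabla^2f)P+\Theta$, where, for $y'=(u',w')$,
\[
\ip{\Theta y}{y'}=\sum_iw_i\cdot\nabla\bar u'(x_i)\,P_iy=\int\nabla u'(x):\sum_i\phi(x_i-x)\,w_i\otimes P_iy\ dx .
\]
Hence $\|\Theta y\|^2\lesssim\sum_in(x_i)|w_i|^2|P_iy|^2$. Each $P_i$ has rank three and bounded norm, so summing over an orthonormal basis gives $\|\Theta\|_{HS}^2\lesssim\cN_1(V)$. Since $\cD V-\Theta$ is symmetric,
\[
\tr\big((\cD V)^2\big)\ge\|\cD V\|_{HS}^2-2\|\Theta\|_{HS}^2 .
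\]
By \eqref{e:bochner} and \eqref{e:bochner2}, $\E\|\cD V\|_{HS}^2\lesssim\E(\delta V)^2+\E\,\cN_2(V)$. The first term is at most $s\|a\|^2$. The second is controlled by \eqref{e:weights} and Step 3.
\end{pf}

\subsection{Averaging and local forms}

Let $\rho_\ell(x)=\ell^{-3}\phi(x/\ell)$. For $\alpha\in C_c^\infty$ supported in the interior of $K$, write $\alpha_R(x)=R^{-3/2}\alpha(x/R)$.

\begin{proposition}\label{p:avg}
Let $g$ be local, and put $\xi(x)=\alpha_R(x)(\tau_xg-\mu(g))$. Then
\begin{itemize}
\item[(a)] $\lim_{\ell\to\infty}\limsup_{R\to\infty}\E\|\rho_\ell*\xi\|_{L^2}^2=0$;
\item[(b)] $\E\sup_p|R^{-1}\int\xi p|^2\to0$, the supremum being over all $p$ with $\|\nabla p\|_{L^2}+R^{-1}\|p\|_{L^2(RK)}\le1$;
\item[(c)] $\E|R^{-3/2}\int\xi|^2\to0$.
\end{itemize}
\end{proposition}

\begin{pf}
The function $g_\ell=\int\rho_\ell(x)\tau_xg\,dx-\mu(g)$ is local, and $\rho_\ell*\xi(x)=\alpha_R(x)\tau_xg_\ell+O(\ell R^{-5/2})$ in mean square. By ($P$), the inner limit in (a) equals $\|\alpha\|_{L^2}^2\,\mu(g_\ell^2)$. This tends to zero by the mean ergodic theorem. For (b), write
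\[
\int\xi p=\int(\rho_\ell*\xi)p+\int\xi(p-\rho_\ell*p),
\]
and use (a) together with $\|p-\rho_\ell*p\|_{L^2}\lesssim\ell$. For (c), use $\int\xi=\int\rho_\ell*\xi$ and the Cauchy--Schwarz inequality.
\end{pf}

A \emph{local form} is a random linear functional
\[
\fl(u,w)=\int b(\omega,x):\nabla u(x)\,dx+\sum_ib_i(\omega)\cdot w_i ,
\]
whose coefficients vanish for $x,x_i$ outside a fixed bounded set and are local functions, uniformly in $x$ and $i$. Translations act on forms and fields by shifting both the configuration and the space variable. By the Cauchy--Schwarz inequality, for every deterministic function $p$,
\begin{equation}\label{e:formbound}
\E\int|p(x)\,\tau_x\fl(Z)|\,dx\le C_\fl\,\|p\|_{L^2}\,(\E\|Z\|^2)^{1/2},
\end{equation}
and the same holds under $\mu$.

Let $\bar\fl$ be the matrix defined by $\bar\fl:E=\mu(\fl(Ex,0))$. For random flows $u$ with $\E\|u\|^2$ bounded,
\begin{equation}\label{e:slow}
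\E\int\alpha_R(x)\,\tau_x\fl(\rho_\ell*u,0)\,dx-\E\int\alpha_R\,\bar\fl:\nabla u\to0\qquad\text{as }R\to\infty\text{ and then }\ell\to\infty .
\end{equation}
Indeed, at a cost $O(1/R)$ we may evaluate $\alpha_R$ at the point where the flow is evaluated. The first term then becomes $\E\int\alpha_R\,\tau_xg:\nabla(\rho_\ell*u)\,dx$, where $g(\omega)=\int b(\omega+x,x)\,dx$ is local and has mean $\bar\fl$. Now move $\rho_\ell$ onto the other factor and apply Proposition \ref{p:avg}(a).

A smooth local function $g$ defines the local form
\[
\fd g(u,w)=\sum_i\nabla_ig\cdot\big(\bar u(x_i)-\bar u(0)+w_i\big).
\]
Suppose that $g_x$ is a smooth local function that also depends smoothly on a parameter $x$. Then
\begin{equation}\label{e:leibniz}
D_y\int\tau_xg_x\,dx=\int\tau_x\fd g_x(y)\,dx+\int\tau_x(\partial_xg_x)\cdot(\bar u(x)-U)\,dx .
\end{equation}
The two sides differ by $\int(\bar u-U)\cdot\nabla_x[g_x(\omega-x)]\,dx$, which vanishes because $\dv\bar u=0$. The identity holds on the torus. It also holds on $\bbR^3$ for compactly supported $y$, with $D_y$ taken inside the integral.

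\subsection{The cell problem}

Fix $s>0$. In this subsection $E,E'$ are traceless matrices, and
\[
\sigma_E=\fd h(Ex,0)=\sum_i\nabla_ih\cdot Ex_i
\]
is the local stress. A field is \emph{supported in} an open set if $u(x)$ and $w_i$ vanish for $x,x_i$ outside a fixed compact subset of it. A \emph{local field} is a field on $\bbR^3$ with bounded support whose components are smooth local functions, with $u$ divergence free and jointly smooth in $x$, with the same kind of bounds. For a local field $Y$, the function $\delta Y$ is smooth local. The Gibbs property gives $\mu(D_Yg)=\mu(g\,\delta Y)$ for smooth local $g$.

\begin{proposition}\label{p:cell}
There is a rotation-invariant bilinear form $q=q_s$ on traceless matrices, depending only on $H,\mu,\phi,s$, with the following property. For each $\ve\in(0,1)$ there are local fields $Y_E$, linear in $E$, such that, with
\[
g_E=\sigma_E+\delta Y_E,\qquad \fr_E(y)=E:\nabla\bar u(0)+\ip{Y_E}{y}+s^{-1}\fd g_E(y),
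\]
the following hold with $C$ independent of $\ve$ and $\ell$.

(i) We have $\mu(g_E)=0$, $\int\mu\big(j(\tau_xY_E,Y_E)\big)dx\le C|E|^2$, and
\[
|\mu(\fr_E(E'x,0))-q(E,E')|\le C\ve|E||E'| .
\]

(ii) Let $\Lambda=(-2\ell,2\ell)^3$, with $\ell$ large depending on $\ve$. There is a local function $\beta$ with $\mu(\beta^2)\le C\ve^2\ell^3$ such that, for large $R$, all $x_0\in RK$, and all fields $Z$ of the finite system supported in $x_0+\Lambda$,
\[
\Big|\E\int\tau_x\fr_E(Z)\,dx\Big|\le|E|\,(\E\,\tau_{x_0}\beta^2)^{1/2}J(Z)^{1/2}.
\]
\end{proposition}

\begin{pf}
For local fields, define
\[
Q(Y,Y')=\int\mu\big(j(\tau_xY,Y')\big)\,dx,\qquad \lambda_E(Y)=s^{-1}\int\mu(D_Y\tau_x\sigma_E)\,dx .
\]
Both integrands have compact support. For the first one, this is because $\mu(\tau_x\delta Y\cdot\delta Y')=\mu(D_{Y'}\tau_x\delta Y)$, so no decay of correlations is involved.

Let $Y_T=\int_{[0,T]^3}\tau_xY\,dx$. Then $T^{-3}\mu(j(Y_T))\to Q(Y)$ as $T\to\infty$, so $Q\ge0$. Also $\lambda_E(Y_T)=T^3\lambda_E(Y)$. Applying \eqref{e:leibniz} and \eqref{e:formbound} to $Y_T$ and letting $T\to\infty$, we find
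\begin{equation}\label{e:lambda}
|\lambda_E(Y)|\le Cs^{-1}|E|\,Q(Y)^{1/2},
\end{equation}
with $C$ independent of $s$. So there is an element $Y_E^*$ of the Hilbert completion of the local fields under $Q$ with $Q(Y_E^*,\cdot)=-\lambda_E$. Set
\begin{equation}\label{e:q}
q(E,E')=E:E'+s^{-1}\mu\big(\fd\sigma_E(E'x,0)\big)-Q(Y_E^*,Y_{E'}^*).
\end{equation}
This form is rotation invariant because $h$, $\phi$ and $\mu$ are. Choose local fields $Y_E$, linear in $E$, with $Q(Y_E-Y_E^*)\le\ve^2|E|^2$.

\emph{Proof of (i).} We have $\mu(\delta Y_E)=0$. The map $E\mapsto\mu(\sigma_E)$ is linear and rotation invariant on traceless matrices, so it is zero. The bound on $Q(Y_E)$ follows from \eqref{e:lambda}.

Let $u'$ be a smooth, compactly supported, divergence-free flow equal to $E'x$ on a very large ball. Then
\[
\mu\big(\fd(\delta Y_E)(E'x,0)\big)=\mu(D_{u'}\delta Y_E)=\mu(\delta u'\,\delta Y_E)=\mu(D_{Y_E}\delta u')=s\lambda_{E'}(Y_E).
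\]
The last equality holds because $\delta u'=\int\tau_x\fd h(u')\,dx$ by \eqref{e:leibniz}, and the integrand equals $\tau_x\sigma_{E'}$ near the support of $Y_E$. The gradient of the flow of $Y_E$ has integral zero, so the term $\ip{Y_E}{\cdot}$ contributes nothing. Hence
\[
\mu(\fr_E(E'x,0))-q(E,E')=Q(Y_E^*-Y_E,Y_{E'}^*),
\]
which proves (i).

\emph{Proof of (ii).} By linearity it suffices to treat one matrix $E$ with $|E|=1$. Write $\cR_E=\int\tau_x\fr_E\,dx$. For a local field $Y$, \eqref{e:leibniz} gives
\[
\mu(\cR_E(Y))=Q(Y_E,Y)+\lambda_E(Y)=Q(Y_E-Y_E^*,Y).
\]
Suppose that $Y$ is supported in $\Lambda$ and depends only on the particles in $4\Lambda$. Then the integrand of $Q(Y)$ vanishes for $|x|>C\ell$, so $Q(Y)\le C\ell^3\mu(j(Y))$. Thus
\begin{equation}\label{e:nearopt}
\mu\big(2\cR_E(Y)-j(Y)\big)\le C\ve^2\ell^3 .
\end{equation}

Let $\cG$ be the $\sigma$-field generated by the particles outside $2\Lambda$ and by the number of particles of each species inside $2\Lambda$. Given $\cG$, the inner positions have density proportional to $e^{-H}$. Using this kernel, define for every configuration
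\begin{equation}\label{e:beta}
\beta^2=\sup_Z\ \mu\big(2\cR_E(Z)-j(Z)\,\big|\,\cG\big),
\end{equation}
where $Z$ runs over fields supported in $\Lambda$ that are smooth functions of the inner positions on the closed cube. Such fields do not move the outer particles, so $\delta Z$ involves only derivatives in the inner positions. By separability and mollification in $x$, we may restrict the supremum to a countable family of jointly smooth fields for each value of the inner particle numbers.

For large $\ell$, everything in \eqref{e:beta} depends only on the particles in $3\Lambda$, and $|\cR_E(Z)|/\|Z\|$ is bounded by a polynomial in their number. So $\beta$ is local.

By monotone convergence, $\mu(\beta^2)$ is the supremum of $\mu(2\cR_E(Y)-j(Y))$ over finite sums $Y=\sum_k1_{S_k}Z_k$. Here the $Z_k$ belong to the countable family, and the $S_k\in\cG$ are disjoint, are determined in $3\Lambda$, and each fix the inner particle numbers. We approximate $1_{S_k}$, boundedly and in probability, by $\cG$-measurable smooth local functions $\gamma_k$ of the particles in $4\Lambda$. To do so, multiply three factors: the indicator of the inner particle numbers, a smooth function of the outer particles, and a smooth cutoff that vanishes when some particle is very close to $\partial(2\Lambda)$. Then $\sum_k\gamma_kZ_k$ is a local field, and $\delta(\gamma_kZ_k)=\gamma_k\delta Z_k$. So \eqref{e:nearopt} passes to the limit, and $\mu(\beta^2)\le C\ve^2\ell^3$.

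For large $R$, the finite system has the same conditional law in $x_0+2\Lambda$ as $\mu$. Freezing the outer particles therefore gives $\E[2\cR_E(Z)-j(Z)]\le\E\,\tau_{x_0}\beta^2$. Optimizing over multiples of $Z$ proves (ii).
\end{pf}

A rotation-invariant bilinear form on traceless matrices is a combination of $E:E'$ and $E:E'^{\,T}$. For $s\ge s_0$, we define $\eta(s)$ to be the coefficient of $E:E'$ in $q_s$. Equivalently, $\eta(s)=q_s(E,E)$ for the simple shear $Ex=(x_2,0,0)$. The term $E:E'^{\,T}$ integrates to zero on gradients of divergence-free flows, so
\begin{equation}\label{e:iso}
\int q(\nabla u',\nabla u)\,dx=\eta(s)\ip{u'}{u},\qquad u,u'\in\bbV .
\end{equation}

\subsection{Homogenization}

\begin{proposition}\label{p:hom}
Let $a,a'$ be forcings, both of kind $(F_1)$ or both of kind $(F_2)$, and let $s,s'\ge s_0$. Let $V=V_s$ and $V'=V'_{s'}$ be the responses to $a$ and $a'$. Then $\eta(s)\ne0$, and
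\[
\E\ip{a'}{V}\to\frac{\kappa(a,a')}{\eta(s)},\qquad \E\big|\ip{V}{V'}-\E\ip{V}{V'}\big|\to0 .
\]
\end{proposition}

\begin{pf}
\emph{Step 1: the macroscopic flow.} The rescaled flows $R^{1/2}a(Rx)$ live on tori of side $L/R$. They are bounded in $L^6$, and their gradients are bounded in $L^2$. Any weak local limit solves the corresponding Stokes problem on $\bbR^3$, whose solution $a_\infty$ in this class is unique \cite{Ga}. In case ($F_1$) it is the flow around a sphere translating with velocity $\theta/6\pi$. Since the forcing functionals have compact support after rescaling, $\ip{a}{a'}\to\kappa(a,a')$, and in particular $\|a\|\to\|a_\infty\|$.

Approximate $a_\infty$ by a smooth, compactly supported, divergence-free flow $u^\circ$, constant near the closed unit ball in case ($F_1$). Put $u_R(x)=R^{-1/2}u^\circ(x/R)$ and $A=\nabla u_R$. Expanding the square shows that
\[
\|a-u_R\|\to\|a_\infty-u^\circ\|,
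\]
which is as small as we wish. Choose $K$ so that its interior contains the support of $\nabla u^\circ$. Given $\ve$, define
\[
\widetilde V=u_R+\int\tau_xY_{A(x)}\,dx,\qquad \cR(Z)=\E\int\tau_x\fr_{A(x)}(Z)\,dx .
\]
For large $R$ the correctors are supported away from the probe, so $\widetilde V$ is a field, and $\E\|\widetilde V\|^2$ is bounded. Since the gradient of each corrector has integral zero,
\begin{equation}\label{e:orth}
\ip{u_R'}{\widetilde V-u_R}=O(1/R)\quad\text{in mean square}
\end{equation}
for any flow $u'_R$ of the same form as $u_R$.

\emph{Step 2: the equation solved by $\widetilde V$.} We claim that, as $R\to\infty$ and uniformly in $Z$,
\begin{equation}\label{e:residual}
J(\widetilde V,Z)=\cR(Z)+o(1)\,(\E\|Z\|^2)^{1/2}.
\end{equation}
The flow $u_R$ does not move the particles in $\Sigma$ relative to the probe. So $W$ drops out of $\delta u_R$, and \eqref{e:leibniz} gives $\delta u_R=\int\tau_x\fd h(u_R)\,dx$. Thus
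\[
\delta\widetilde V=\int\tau_x\big(g_{A(x)}+e_x\big)dx,\qquad e_x=\sum_i\nabla_ih\cdot\big(\bar u_R(x+x_i)-\bar u_R(x)-A(x)x_i\big).
\]
The error $e_x$ vanishes for $x\notin RK$. Up to local factors, its derivatives in the positions are $O(R^{-5/2})$, and $\partial_xe_x=O(R^{-7/2})$.

Now write $J(\widetilde V,Z)=\E\ip{\widetilde V}{Z}+s^{-1}\E\,D_Z\delta\widetilde V$, with $Z=(u,w)$, and apply \eqref{e:leibniz}. By \eqref{e:sob} and \eqref{e:formbound}, the terms containing $e_x$ are $O(1/R)(\E\|Z\|^2)^{1/2}$. So is the cost of replacing $\int A:\nabla u$ by $\int A:\nabla\bar u$. What remains, apart from $\cR(Z)$, is
\[
s^{-1}\sum_{k=1}^3\E\int\tau_xg_{\partial_kA(x)}\,(\bar u(x)-U)_k\,dx .
\]
The entries of $\partial_kA$ have the form $R^{-1}\alpha_R$, and $\mu(g_E)=0$. By Proposition \ref{p:avg}(b) and \eqref{e:sob}, this term is $o(1)(\E\|Z\|^2)^{1/2}$. This proves \eqref{e:residual}.

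\emph{Step 3: cutting the error into cells.} Write $\eta=\eta(s)$, and let
\[
Z=\widetilde V-\eta V,\qquad Z^\circ=(u,w)=u_R-\eta V .
\]
By Proposition \ref{p:reg}(ii), $\tn{Z^\circ}\lesssim1$. In this step, implied constants may depend on $s$ and $u^\circ$, but not on $\ve$ or $\ell$. The symbol $o(1)$ refers to $R\to\infty$ followed by $\ell\to\infty$.

Choose $\chi\in C_c^\infty((-1,1)^3)$ whose integer translates sum to one, and put $\chi_k(x)=\chi(x/\ell-k)$. Let $\Pi$ be the divergence-free, mean-zero vector field on the torus with $\curl\Pi=u-\rho_\ell*u$. Since $\phi$ is radial, $|1-\widehat{\rho_\ell}(\zeta)|\lesssim\min(1,\ell^2|\zeta|^2)$. Hence
\[
\|\nabla^p\Pi\|_{L^2}\lesssim\ell^{2-p}\|u\|,\qquad p=0,1,2 .
\]
For $k\in\bbZ^3$ with $\ell k\in RK$, define
\[
Z_k=\big(\curl(\chi_k\Pi),\,(\chi_k(x_i)w_i)_i\big)+\int\chi_k(x)\,\tau_xY_{A(x)}\,dx=:Z_k'+Z_k'' .
\]
For large $\ell$ and $R$, these are fields supported in $\ell k+\Lambda$. In the region on which $\cR$ depends,
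\begin{equation}\label{e:split}
Z=(\rho_\ell*u,0)+\sum_kZ_k .
\end{equation}

The map $Z^\circ\mapsto(Z_k')_k$ is linear, satisfies $\sum_k\|Z_k'\|^2\lesssim\|Z^\circ\|^2$, and commutes with each $\Delta_I$. It commutes with $\cD$ up to the terms in which $\chi_k(x_i)$ is differentiated. The squared Hilbert--Schmidt norms of those terms sum to at most $C\sum_i|w_i|^2$. By Proposition \ref{p:reg}(i),
\[
\sum_kJ(Z_k')\lesssim\sum_k\tn{Z_k'}^2\lesssim\tn{Z^\circ}^2\lesssim1 .
\]
For $Z_k''$, replace $A(x)$ by $E=A(\ell k)$ and use ($P$). For fixed $\ell$, and uniformly in $k$,
\[
J(Z_k'')=\mu\Big(j\Big(\int\chi(x/\ell)\,\tau_xY_E\,dx\Big)\Big)+o(R^{-3}).
\]
As a quadratic form in $E$, the first term divided by $\ell^3$ converges to $Q(Y_E)\int\chi^2$ as $\ell\to\infty$. It is therefore at most $C\ell^3|E|^2$ for large $\ell$. Since $\sum_k\ell^3|A(\ell k)|^2\to\|u^\circ\|^2$, we conclude that $\sum_kJ(Z_k)\lesssim1$ for large $\ell$ and then large $R$.

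In $\cR(Z_k)$, replace $A(x)$ by $A(\ell k)$. By \eqref{e:formbound}, the total cost is $o(1)$. Proposition \ref{p:cell}(ii) and ($P$) then give
\[
\sum_k|\cR(Z_k)|\lesssim\ve\sum_k\ell^{3/2}|A(\ell k)|\,J(Z_k)^{1/2}+o(1)\lesssim\ve+o(1).
\]
For the first term of \eqref{e:split}, we use \eqref{e:slow}, Proposition \ref{p:cell}(i), \eqref{e:iso} and \eqref{e:orth}:
\[
\cR(\rho_\ell*u,0)=\E\int q(A,\nabla u)+O(\ve)+o(1)=\eta\,\E\ip{u_R}{Z}+O(\ve)+o(1).
\]
Combining these estimates with \eqref{e:J} and \eqref{e:residual}, we get
\[
J(Z)=J(\widetilde V,Z)-\eta\,\E\ip aZ\le|\eta|\,\|u_R-a\|\,J(Z)^{1/2}+C\ve+o(1).
\]
The left side does not depend on $\ell$. Therefore
\begin{equation}\label{e:corrector}
\limsup_{R\to\infty}\E\|\widetilde V-\eta V\|^2\le\eta^2\|a_\infty-u^\circ\|^2+2C\ve .
\end{equation}
We can make the right side arbitrarily small by choosing first $u^\circ$ and then $\ve$.

\emph{Step 4: conclusion.} Approximate $a'$ by $u_R'$ as in Step 1. By \eqref{e:orth} and \eqref{e:corrector}, $\eta\,\E\ip{a'}{V}\to\kappa(a,a')$. Taking $a'=a$ with $\kappa(a,a)>0$ shows that $\eta\ne0$.

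Let $\widetilde V'$ be the corresponding approximation of $\eta(s')V'$, with strain $A'$ and correctors $Y'_E$. Up to an error that is $O(1/R)$ in mean,
\[
\ip{\widetilde V}{\widetilde V'}=\ip{u_R}{u_R'}+\int\tau_xp_{A(x),A'(x)}\,dx,\qquad p_{E,E'}=\int\ip{Y_E}{\tau_xY'_{E'}}\,dx .
\]
The function $p_{E,E'}$ is local and bilinear in $(E,E')$. By Proposition \ref{p:avg}(c), $\ip{\widetilde V}{\widetilde V'}$ converges in mean to a constant. The second claim now follows from \eqref{e:corrector}.
\end{pf}

\subsection{Proofs of the theorems}

Let $\cK=D\delta$, regarded as the nonnegative self-adjoint operator $DD^*$ on square integrable fields. Then $V_s=s(s+\cK)^{-1}a$. For fields $Y,Y'$, let $\nu^{Y,Y'}$ be the spectral measure defined by $\E\ip{Y'}{b(\cK)Y}=\int b\,d\nu^{Y,Y'}$.

\medskip
\begin{pf}[Proof of Theorem \ref{t:bulk}]
For a forcing of either kind, $\tn a=\|a\|$. By Proposition \ref{p:reg}(i),
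\begin{equation}\label{e:moment}
\int\lambda\,\nu^{a,a}(d\lambda)=\E(\delta a)^2\lesssim1 .
\end{equation}
So the measures $\nu^{a,a}$ are tight on $[0,\infty)$. Their Stieltjes transforms converge for $s\ge s_0$, by Proposition \ref{p:hom}. A finite measure is determined by its Stieltjes transform on a half-line. Hence, by polarization, there is a probability measure $\nu$ with finite mean such that, for all bounded continuous $b$ and all $s\ge s_0$,
\begin{equation}\label{e:spectral}
\int b\,d\nu^{a,a'}\to\kappa(a,a')\int b\,d\nu,\qquad \frac1{\eta(s)}=\int\frac{s}{s+\lambda}\,\nu(d\lambda).
\end{equation}
The measure $\nu$ is the same for ($F_1$) and ($F_2$), because $\eta$ is. The second formula extends $\eta$ to $\mathbb C\setminus(-\infty,0]$, and the first then gives the claimed convergence.

If $S$ is a nonzero Stieltjes function, then so is $1/(sS(s))$ \cite[Chapters 6--7]{SSV}. Applied to $S(s)=\int(s+\lambda)^{-1}\nu(d\lambda)$, this gives
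\[
\eta(s)=c+\int_{[0,\infty)}\frac{\hat\nu(d\lambda)}{s+\lambda}
\]
for a positive measure $\hat\nu$. As $s\to\infty$, \eqref{e:spectral} shows that $s(\eta(s)-1)\to\int\lambda\,d\nu$. So $c=1$ and $\hat\nu$ is finite. We take $G(t)=\int e^{-\lambda t}\hat\nu(d\lambda)$.

Suppose that $G\equiv0$, and let $E$ be the simple shear. In \eqref{e:q}, the second term is a constant times $s^{-1}$, and the third is $O(s^{-2})$ by \eqref{e:lambda}. They cancel for all $s\ge s_0$, so both vanish. Hence $\lambda_E=0$.

Test this with $u=0$ and $w_i=\gamma(x_i)\int\nabla_i\tau_x\sigma_E\,dx$, where $\gamma\ge0$ is a smooth cutoff. Since $\mu$ is locally equivalent to a Poisson process, continuity shows that $\int\nabla_i\tau_x\sigma_E\,dx=0$ for every configuration. For a finite configuration,
\[
\int\tau_x\sigma_E\,dx=\sum_i\nabla_iH\cdot Ex_i .
\]
This quantity is thus independent of the positions, and it is zero when the particles are far apart. So $H$ is invariant under the shear flow. That flow separates the particles of almost every configuration, and therefore $H$ does not depend on the positions.
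\end{pf}

\begin{pf}[Proof of Theorem \ref{t:probe}]
For a field $Y$, define along the dynamics
\[
S^Y_t=-\int_0^t\delta Y\,dt'+\sqrt2\int_0^t\ip{Y}{d\mathbf B}.
\]
By \eqref{e:sde}, $\sqrt R\,\theta\cdot X(t)=S^a_t$ for the forcing ($F_1$).

Take times $0=t_0<\dots<t_p=T$ and fields $a_1,\dots,a_p$. Let $a(t)=a_k$ on $(t_{k-1},t_k]$, and put
\[
S=\sum_k\big(S^{a_k}_{t_k}-S^{a_k}_{t_{k-1}}\big),\qquad Y_t=\int_t^Te^{-(t'-t)\cK}a(t')\,dt',\qquad Z_t=a(t)-\cK Y_t .
\]
The function $g_t=-\delta Y_t$ solves $\partial_tg_t=\delta(a(t)+Dg_t)$ with $g_T=0$, and it is smooth in the positions. It\^o's formula gives
\begin{equation}\label{e:mart}
S=-\delta Y_0(\omega_0)+\sqrt2\int_0^T\ip{Z_t(\omega_t)}{d\mathbf B_t}.
\end{equation}
The two terms are orthogonal. For a single interval and any square integrable field $Y$, this yields
\begin{equation}\label{e:var}
\E(S_t^Y)^2=2\int\frac{1-e^{-\lambda t}}{\lambda}\,\nu^{Y,Y}(d\lambda)\le2t\,\E\|Y\|^2 .
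\end{equation}

Now let the $a_k$ be forcings, all of the same kind. The functions $\lambda\mapsto s/(s+\lambda)$, $s\ge s_0$, span a dense subspace of $C_0[0,\infty)$. By \eqref{e:moment}, their span approximates every bounded continuous function in $L^2(\nu^{a,a})$, uniformly in $R$. Hence Proposition \ref{p:hom} and \eqref{e:spectral} imply that, for bounded continuous $b,b'$,
\begin{equation}\label{e:conc}
\ip{b(\cK)a}{b'(\cK)a'}\to\kappa(a,a')\int bb'\,d\nu\qquad\text{in mean}.
\end{equation}
Each of $Y_t$, $\cK Y_t$ and $Z_t$ is a finite sum of fields of the form $b(\cK)a_k$.

By \eqref{e:conc} and stationarity, the quadratic variation $2\int_0^T\|Z_t(\omega_t)\|^2dt$ converges in mean to a constant. By the Dambis--Dubins--Schwarz theorem, the martingale in \eqref{e:mart} is asymptotically Gaussian and independent of $\omega_0$.

For the other term, let $\varphi(z)=\E\,e^{iz\,\delta Y_0}$. Integration by parts and \eqref{e:conc} give
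\[
\varphi'(z)=-z\,\E\big[\ip{Y_0}{\cK Y_0}\,e^{iz\,\delta Y_0}\big]=-cz\,\varphi(z)+o(1)
\]
for a constant $c\ge0$, locally uniformly in $z$. So $\varphi(z)\to e^{-cz^2/2}$. Thus $S$ is asymptotically Gaussian, and its variance converges to that of the limit.

The limiting variance has the form $\sum_{k,l}\kappa(a_k,a_l)c_{kl}$, where $c_{kl}$ depends only on $\nu$ and on the times. For ($F_1$), $\kappa=\theta\cdot\theta'/6\pi$, so the coordinates of the limit are independent. They inherit stationary increments from $X$. By \eqref{e:var},
\[
m(t)=\frac1{3\pi}\int\frac{1-e^{-\lambda t}}{\lambda}\,\nu(d\lambda),
\]
and \eqref{e:mw} follows from \eqref{e:spectral}.

For tightness, note that $S^a$ is the sum of a Brownian motion of bounded variance and a drift. By \eqref{e:moment}, the increment of the drift over $[t',t]$ has mean square at most $C(t-t')^2$. Kolmogorov's criterion applies to both parts.

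It remains to check \eqref{e:gle}. Denote Laplace transforms by a tilde. A centered process $X_\infty$ started at zero has the covariance of a process with stationary increments and variance $m$ if and only if
\[
\E\big[\tilde X_\infty(s)\tilde X_\infty(s')\big]=\frac{s^2\tilde m(s)+s'^2\tilde m(s')}{2ss'(s+s')},\qquad s,s'>0.
\]
Let $\Xi(t)=6\pi\big(X_\infty(t)+\int_0^tG(t-t')X_\infty(t')\,dt'\big)$, so that $\tilde\Xi=6\pi\eta\tilde X_\infty$. By \eqref{e:mw}, the Gaussian process $\Xi$ satisfies the same identity with $s^2\tilde m(s)$ replaced by $12\pi\eta(s)$. So $F_{\rm th}=\dot\Xi$ is stationary and has the stated covariance.
\end{pf}

\begin{pf}[Proof of Theorem \ref{t:two}]
Let $Y=\sum_iY_i$, where $Y_i=c_1^{-1}R^{-5/2}P_i^*\psi(x_i/R)$ and $i$ runs over the tracers. Converting the Stratonovich integral to It\^o form gives $\Psi_R=S^Y$.

Let $a$ be the forcing ($F_2$). The slip component of $Y$ has mean square norm $O(R^{-2})$. The flow component of $Y-a$ represents the functional
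\[
u\mapsto c_1^{-1}R^{-5/2}\int(\tau_xg-c_1)\,\psi(x/R)\cdot u(x)\,dx,\qquad g=\sum_{\text{tracers}}\phi(x_i),
\]
up to an error of mean square norm $O(R^{-2})$, by \eqref{e:sob}. Since $\mu(g)=c_1$, Proposition \ref{p:avg}(b) gives $\E\|Y-a\|^2\to0$. By \eqref{e:var}, $\Psi_R(t)-S_t^a\to0$ in mean square.

The previous proof shows that $S^a$ is asymptotically Gaussian, with variance $6\pi\kappa(a,a)m(t)$. Finally, by \eqref{e:var} applied to labeled particles, the diagonal terms sum to at most $2t\,\E\sum_i\|Y_i\|^2=O(R^{-2})$.
\end{pf}

\subsection{Verification of the assumptions}\label{s:example}

Consider the energy \eqref{e:example}. For ($H_1$), give each particle its $F$-term and half of its pair energy, spread this amount with a smooth radial kernel, and take $r$ large enough.

A smooth, nonnegative, compactly supported function satisfies $|\nabla\Phi|^2\le C\Phi$. Hence
\[
\sum_j|\nabla\Phi(x-x_j)|\le C\sqrt{n_I}\Big(\sum_j\Phi(x-x_j)\Big)^{1/2},\qquad x\in I .
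\]
This gives ($H_2$) for the pair term, and ($H_3$) is clear for that term.

Suppose that $F$ is constant on $[K_0,\infty)$. The $F$-term of particle $i$ is bounded. Its derivatives vanish unless $\sum_jb(x_i-x_j)<K_0$, in which case $\sum_j|\nabla b(x_i-x_j)|^2\le CK_0$. This gives ($H_3$). It also bounds the $\ell^1$ norm of the gradient of the term by a constant times the square root of the number of neighbors.

Deleting $I$ changes only the terms of $I$ and those of nearby particles $i$ with $\sum_{j\notin I}b(x_i-x_j)<K_0$. There are boundedly many such particles. Indeed, $b(0)>0$, so a small cell containing one of them contains boundedly many particles. Thus ($H_2$) holds for the full energy.

Finally, suppose that ($H_1$)--($H_3$) hold and that the Gibbs measure $\mu$ is unique. It is then invariant under rigid motions and extremal, hence ergodic. By ($H_2$), the law of the particles in a bounded window has a density of at most $C^{N+1}$ relative to a Poisson process, where $N$ is their number. So any sequence of laws of $\omega-x$, with $x\in RK$ and $R\to\infty$, has a subsequence that converges on all local functions. Since the interaction has finite range and the probe recedes to infinity, the limit satisfies the Dobrushin--Lanford--Ruelle equations (see \cite{De}). It therefore equals $\mu$, which proves ($P$).

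\end{document}
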